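\documentclass[11pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\epsilon}
\newcommand{\di}{\partial}
\newcommand{\dibar}{\bar\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[The Oka principle on Lipschitz domains]
{The Oka principle on pseudoconvex domains with Lipschitz boundary}
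\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a relatively compact pseudoconvex domain with Lipschitz boundary
in a Stein manifold of dimension $n$. We prove the Oka principle, with
parameters and approximation, for smooth fiber bundles over $\bar D$ which
are holomorphic over $D$ and have Oka fibers. It also holds for bundles of
Sobolev class $W^s$, $s>n$. For bundles of class $\cC^r$ derivatives are
lost: any loss greater than $n-\frac12$ suffices, and in general no loss
smaller than $n-1$ does. The principle fails for domains with merely
continuous boundary. The main analytic step extends Kohn's global regularity
theorem for the $\dibar$-equation to all Lipschitz pseudoconvex domains.
\end{abstract}
\maketitle

\section{Introduction}
Let $S$ be a Stein manifold of dimension $n$. A {\em Lipschitz pseudoconvex
domain} is a pseudoconvex open set $D\Subset S$, not necessarily connected,
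which near each boundary point is the region above the graph of a Lipschitz
function in local coordinates. For $r\in\Z_+\cup\{\infty\}$ we write
$\cA^r(D)$ for the $\cC^r$ functions on $\bar D$ which are holomorphic in $D$,
and $\cA(D)=\cA^0(D)$. An {\em $\cA^r_Y(D)$-bundle} is a fiber bundle
$h\colon X\to\bar D$, with fiber a complex manifold $Y$, whose transition maps
are $\cC^r$ up to the boundary and holomorphic over $D$. Its continuous
sections form the space $\Gamma(\bar D,X)$. Its $\cC^r$ sections which are
holomorphic over $D$ form the space $\Gamma^r_\cA(D,X)$, with the $\cC^r$
topology. The manifold $Y$ is {\em Oka} if holomorphic maps to $Y$ from
neighborhoods of compact convex sets in any $\C^N$ are uniform limits, on
these sets, of entire maps.

Drinovec Drnov\v sek and Forstneri\v c \cite[Theorem 1.7]{DF} proved that
$\Gamma^r_\cA(D,X)\hookrightarrow\Gamma(\bar D,X)$ is bijective on path
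components when $Y$ is Oka and $D$ is {\em strongly} pseudoconvex with
$\cC^\ell$ boundary, $\ell\ge\max\{2,r\}$. Stopar \cite{Stopar} treated
1-convex domains with strongly pseudoconvex boundary. Recently
Forstneri\v c \cite{F26} obtained the parametric principle in the little
H\"older--Zygmund classes on strongly pseudoconvex domains with $\cC^2$
boundary. These results rest on local convexification of the boundary and on
uniform or H\"older estimates for $\dibar$. Both tools are unavailable on
weakly pseudoconvex domains, where the closest result known to us is Sebbar's
theorem \cite{Sebbar} on principal bundles of class $\cA^\infty$ over domains
in $\C^n$. We show that neither strong pseudoconvexity nor differentiability
of the boundary is needed.

\begin{theorem}\label{main}
Let $D\Subset S$ be a Lipschitz pseudoconvex domain and let $X\to\bar D$ be an
$\cA^\infty_Y(D)$-bundle with Oka fiber. Then for every
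$r\in\{0,1,\ldots,\infty\}$ the inclusion
$\Gamma^r_\cA(D,X)\hookrightarrow\Gamma(\bar D,X)$ is a weak homotopy
equivalence.
\end{theorem}

Taking $X=\bar D\times Y$ gives the same statement for maps $\bar D\to Y$.
The theorem covers every smoothly bounded pseudoconvex domain, including those
whose closure has no Stein neighborhood basis. A version with approximation is
Theorem \ref{main-bis}.

For bundles of finite regularity the appropriate scale is that of the
$L^2$-Sobolev spaces. For an open set $A\Subset S$ let $W^s(A)$ be the Hilbert
space of restrictions to $A$ of $W^s$ functions on a fixed neighborhood of
$\bar A$, with the quotient norm. Let $W^s_\cO(A)$ be its subspace of
holomorphic functions. For $s>n$ these are Banach algebras contained in
$\cC(\bar A)$.

\begin{definition}
Let $n<s<\infty$. A function on a relatively open subset of
$\bar D\times\C^l$ is {\em of class $\cW^s$} if near each point $(z_0,y_0)$ it
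is given by a holomorphic map from a neighborhood of $y_0$ to
$W^s_\cO(U\cap D)$, where $U$ is a neighborhood of $z_0$. We put
$\cW^\infty=\cA^\infty$. Maps, sections and bundles of class $\cW^s$ are
defined in local coordinates, and $\Gamma^s_\cW(D,X)$ is the space of sections
of class $\cW^s$, topologized by the local $W^s$ norms.
\end{definition}

\begin{theorem}\label{Sobolev}
Let $D\Subset S$ be a Lipschitz pseudoconvex domain and let $X\to\bar D$ be a
bundle with Oka fiber.
\begin{itemize}
\item[(i)] If $X$ is of class $\cW^s$, $s>n$, then
$\Gamma^s_\cW(D,X)\hookrightarrow\Gamma(\bar D,X)$ is a weak homotopy
equivalence.
\item[(ii)] If $X$ is of class $\cA^r$, $r\ge n$, and
$0\le\sigma<r-n+\frac12$, then every continuous section is homotopic to a
holomorphic section of H\"older class $\cC^\sigma(\bar D)$. In particular, it
is homotopic to a section of class $\cA^{r-n}$.
\end{itemize}
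\end{theorem}

One would like to have (ii) with $\sigma=r$, as in \cite{DF}, and to dispense
with the Lipschitz condition. Both are impossible, already for the fiber $\C$,
for which continuous sections always exist.

\begin{theorem}\label{examples}
\begin{itemize}
\item[(a)] There is a pseudoconvex domain $D\Subset\C^2$ with $\cC^\infty$
boundary which carries, for every $r\in\Z_+$, an $\cA^r_\C(D)$-bundle without
sections of class $\cA^r$.
\item[(b)] For each $n\ge2$ there is a Lipschitz pseudoconvex domain
$D\Subset\C^n$ which carries, for every $r\in\Z_+$, an $\cA^r_\C(D)$-bundle
without holomorphic sections of class $\cC^\sigma(\bar D)$ for any
$\sigma\ge0$ with $\sigma>r-n+1$.
\item[(c)] There is a pseudoconvex domain $D\Subset\C^2$, whose boundary is
locally the graph of a continuous function, which carries an
$\cA^\infty_\C(D)$-bundle without sections of class $\cA^0$.
\end{itemize}
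\end{theorem}

Thus for $n\ge 2$ the critical loss of derivatives on Lipschitz domains lies
in $[n-1,n-\frac12]$. We do not determine it exactly (Problem \ref{open}). The
examples adapt the method by which Sibony \cite{Sibony} and Berndtsson
\cite{Ber} disproved uniform estimates for $\dibar$; see also Du \cite{Du}.

The positive results depend on the following linear theorem, in which
$W^\infty(D)=\cC^\infty(\bar D)$.

\begin{theorem}\label{dbar}
Let $D\Subset S$ be a Lipschitz pseudoconvex domain, $0<s\le\infty$ and
$q\ge1$. Every $\dibar$-closed $(p,q)$-form $\alpha$ with coefficients in
$W^s(D)$ equals $\dibar u$ for a form $u$ with coefficients in $W^s(D)$. If
$s<\infty$, then $u$ is given by a bounded linear operator.
\end{theorem}

For $\cC^\infty$ boundaries this is Kohn's theorem \cite{Kohn}. Piecewise
smooth boundaries were treated by Michel and Shaw \cite{MS}, and Harrington
\cite{Har} obtained estimates up to an order depending on the smoothness of
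$bD$, for instance in $W^1$ when $bD$ is $\cC^2$. The case $s=1$ of Theorem
\ref{dbar} answers a question of Shaw \cite[Problem 3]{Shaw}; see also
\cite[Remark 5.10]{FLS}.

In \S2 we prove Theorem \ref{dbar} with values in vector bundles. In \S3 we
construct Lipschitz pseudoconvex subdomains of $D$, which take the place of
convex bumps. In \S4 we linearize neighborhoods of sections. Theorems
\ref{main} and \ref{Sobolev} are proved in \S5, following the spray gluing
scheme of \cite{DF}, and Theorem \ref{examples} is proved in \S6.

\section{The $\dibar$-equation on Lipschitz domains}
Let $G$ be an open set in a complex manifold. A tangent vector $v$ at $p\in bG$
is {\em inward} if, in local coordinates, $z+tv'\in G$ for all $z\in\bar G$
near $p$, all $v'$ near $v$ and all small $t>0$. The inward vectors form an
open convex cone which does not depend on the coordinates. This cone is
nonempty precisely when $G$ is Lipschitz near $p$.

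In \S4 we shall solve $\dibar$ on domains in the total space $X$, so we work
in the following setting. It includes all Lipschitz pseudoconvex domains in $S$.

\begin{definition}\label{admissible}
A complex manifold $\Omega$ of dimension $d$, given as a dense open subset of
a compact Hausdorff space $\bar\Omega$, is {\em admissible} if:
\begin{itemize}
\item[(i)] $(\bar\Omega,\Omega)$ is covered by charts of the form
$(B\cap\bar G,B\cap G)$, where $B\subset\C^d$ is a ball, $G$ is Lipschitz in
$B$ and $B\cap G$ is pseudoconvex; the charts are holomorphic on $\Omega$ and
the transition maps are smooth up to the boundary;
\item[(ii)] there is a real function $\varphi\in\cC^\infty(\bar\Omega)$ whose
Levi form $\cL_\varphi$ is positive definite at every point of $\bar\Omega$.
\end{itemize}
\end{definition}

Let $E\to\bar\Omega$ be a vector bundle which is holomorphic over $\Omega$. We
assume that either its transition matrices are smooth and $s>0$, or they are
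of class $W^s$ and $s>d$. Denote by $W^s_q$ the space of $E$-valued
$(0,q)$-forms of class $W^s$, and by $Z^s_q$ its subspace of closed forms.

For finite $s$, $0<\e<1$ and a function $u$ on $\C^d$ put
$\|u\|_{s,\e}=\|(1+\e|\xi|)^s\hat u\|_{L^2}$. Multiplication by a
$\cC^\infty_0$ function, and smooth changes of variables on a fixed compact
set, are bounded in this norm uniformly in $\e$. For integer $s$ this follows
from the product and chain rules, and in general by interpolation. The same
holds for multiplication by $g\in W^s(\C^d)$ when $s>d$. Indeed, Young's
inequality gives
\[
 \|gu\|_{s,\e}\le C\|\hat g\|_{L^1}\|u\|_{s,\e}
 +C\e^s\|g\|_{W^s}\|\hat u\|_{L^1},
\]
and $\|\hat u\|_{L^1}\le C\e^{-d}\|u\|_{s,\e}$.

Cover $\bar\Omega$ by finitely many small charts over which $E$ is trivial.
Choose concentric balls $B_j''\Subset B_j'\Subset B_j$ and a smooth partition
of unity $\chi_j$ with $\supp\chi_j\subset B_j''$. Put $w=e^{-\varphi/\e}$ and
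\[
 N_\e(\alpha)=\sum_j\inf\{\|\beta\|_{s,\e}\colon
 \beta=\chi_jw\alpha\ \text{ on }B_j\cap G_j\}.
\]
For fixed $\e$ this is an equivalent norm on $W^s_q$. By the preceding
paragraph, on forms supported in a fixed compact part of one chart it is
equivalent, uniformly in $\e$, to the corresponding infimum for $w\alpha$ in
that chart.

\begin{proposition}\label{solution}
For $q\ge1$ and all small $\e>0$ there is a linear operator
$T_\e\colon Z^s_q\to W^s_{q-1}$ such that $\dibar T_\e\alpha=\alpha$ and
$N_\e(T_\e\alpha)\le C\e^{1/2}N_\e(\alpha)$, with $C$ independent of $\e$. If
$E$ is smooth, one operator serves for any given finite set of exponents $s$.
\end{proposition}

\begin{proof}
We solve the equation locally with a small constant and then patch. The first
step is a form of Calder\'on's reproducing formula with kernels supported in a
cone, as in Rychkov \cite{Ryc}. Shi and Yao \cite{SY} used such formulas for
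$\dibar$ on strongly pseudoconvex domains.

{\em Step 1: A decomposition by convolutions.}
Work in one chart, omit the index $j$, and extend $\varphi$ to a function in
$\cC_0^\infty(\C^d)$. Fix an integer $m>s$ and a short inward vector $v$ (any
short vector in an interior chart). Choose $\theta\in\cC^\infty_0(\C^d)$,
supported in a small neighborhood of $-v$ in the unit ball, with integral one
and with vanishing moments of orders $1,\ldots,m-1$. For $\nu\ge0$ put
\[
 \theta_\nu(x)=(2^\nu/\e)^{2d}\theta(2^\nu x/\e),\qquad
 a_\nu=\theta_\nu-\theta_{\nu-1},\qquad b_\nu=\theta_\nu+\theta_{\nu-1},
\]
where $\theta_{-1}=0$. If the chart and $\e$ are small, then
\begin{equation}\label{cone}
 z-\supp\theta_\nu\subset G\qquad(z\in\bar G\cap\bar B',\ \nu\ge0).
\end{equation}
Also $\sum_{\nu\le\mu}b_\nu*a_\nu=\theta_\mu*\theta_\mu$ tends to the Dirac
mass as $\mu\to\infty$. We claim that, uniformly in $\e$,
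\begin{align}
 \sum_\nu4^{\nu s}\|w(a_\nu*u)\|_{L^2}^2&\le C\|wu\|_{s,\e}^2,
 \label{analysis}\\
 \Big\|w\sum_\nu b_\nu*v_\nu\Big\|_{s,\e}^2
 &\le C\sum_\nu4^{\nu s}\|wv_\nu\|_{L^2}^2.\label{synthesis}
\end{align}
Rescale $x\mapsto\e x$. The norm becomes that of $W^s$, the kernels are
supported in the unit ball, and the derivatives of $\log w$ of each positive
order are bounded uniformly in $\e$. If $w$ is replaced by $1$, the claims
follow from Plancherel's theorem, the Cauchy--Schwarz inequality and the bounds
\[
 \sum_\nu4^{\nu s}|\hat a_\nu(\xi)|^2\le C(1+|\xi|)^{2s},\qquad
 \sum_\nu4^{-\nu s}|\hat b_\nu(\xi)|^2\le C(1+|\xi|)^{-2s}.
\]
These hold because $0<s<m$,
$|\hat a_\nu|\le C\min\{1,|2^{-\nu}\xi|^m\}$ for $\nu\ge1$, and
$|\hat b_\nu|\le C(1+2^{-\nu}|\xi|)^{-m}$.

For general $w$, take a smooth partition of unity $\eta_k=\eta(\cdot-k)$,
$k\in\Z^{2d}$. The localization principle \cite[\S2.4.7]{Tri} says that
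$\|u\|^2_{W^s}\approx\sum_k\|\eta_ku\|^2_{W^s}$. Near $\supp\eta_k$ the
functions $(w/w(k))^{\pm1}$ are uniformly bounded multipliers, so
$\|wu\|^2_{W^s}\approx\sum_kw(k)^2\|\eta_ku\|^2_{W^s}$. The convolutions on
$\supp\eta_k$ involve only a cube of fixed size around $k$. Apply the
unweighted inequalities there, multiply by $w(k)^2$ and sum over $k$. This
proves the claims.

{\em Step 2: Local solutions.}
Let $\alpha\in Z^s_q$. By \eqref{cone}, the form $a_\nu*\alpha$ is well
defined and closed on the pseudoconvex set $B'\cap G$, on which
$\cL_{2\varphi/\e}\ge c/\e$. By H\"ormander's theorem \cite{Hor}, the solution
of $\dibar v_\nu=a_\nu*\alpha$ of minimal weighted norm satisfies
\[
 \|wv_\nu\|_{L^2(B'\cap G)}\le C\e^{1/2}\|w(a_\nu*\alpha)\|_{L^2(B'\cap G)}.
\]
Extend $v_\nu$ by zero and set $T^j\alpha=\sum_\nu b_\nu*v_\nu$. There is a
form $u$ on $\C^d$ which equals $\alpha$ on the part of $G$ near $\bar B'$ and
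satisfies $\|wu\|_{s,\e}\le CN_\e(\alpha)$. On $B'\cap G$ we have
$a_\nu*u=a_\nu*\alpha$. Hence \eqref{analysis} and \eqref{synthesis} give
\begin{equation}\label{local}
 \|wT^j\alpha\|_{s,\e}\le C\e^{1/2}N_\e(\alpha).
\end{equation}
For $z\in B''\cap G$ the set $z-\supp b_\nu$ is a compact subset of
$B'\cap G$. Therefore $\dibar T^j\alpha=\sum_\nu b_\nu*a_\nu*\alpha=\alpha$ on
$B''\cap G$.

{\em Step 3: Patching.}
Put $T^0\alpha=\sum_j\chi_jT^j\alpha$. Then $\dibar T^0\alpha=\alpha-J\alpha$,
where $J\alpha=-\sum_j\dibar\chi_j\wedge T^j\alpha$. The form $J\alpha$ is
closed, so $J$ maps $Z^s_q$ to itself. By \eqref{local}, both $T^0$ and $J$
have norm at most $C\e^{1/2}$ with respect to $N_\e$. For small $\e$ we may
thus take $T_\e=T^0\sum_{k\ge0}J^k$. The construction depends on $s$ only
through $m$ and the required smallness of $\e$, which proves the last assertion.
\end{proof}

\begin{corollary}\label{smooth}
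If $E$ is smooth, then $Z^\infty_q$ is dense in $Z^s_q$ for $q\ge0$, and
$Z^\infty_q=\dibar W^\infty_{q-1}$ for $q\ge1$.
\end{corollary}

\begin{proof}
Let $\alpha\in Z^s_q$ and $k>s$, and choose $T=T_\e$ for the exponents $s$ and
$k$. The forms $\beta_\nu=\sum_j\chi_j(\theta^j_\nu*\alpha)$, with the
convolutions taken in the respective charts, are smooth and tend to $\alpha$
in $W^s$. Moreover,
$\dibar\beta_\nu=\sum_j\dibar\chi_j\wedge(\theta_\nu^j*\alpha-\alpha)\to0$ in
$W^s$. Hence $\beta_\nu-T\dibar\beta_\nu\in Z^k_q$ tends to $\alpha$ in $W^s$.
Approximating successively in $Z^k_q,Z^{k+1}_q,\ldots$ with summable errors
proves density.

If $\alpha\in Z^\infty_q$, choose solutions $u_k\in W^k_{q-1}$ for all $k\ge1$.
By density we can modify $u_{k+1}$ by a smooth closed form so that
$\|u_{k+1}-u_k\|_{W^k}<2^{-k}$. The limit is a smooth solution.
\end{proof}

Taking $E=\Lambda^{p,0}T^*S$ proves Theorem \ref{dbar}. We also need Theorems
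A and B in the following form.

\begin{corollary}\label{AB}
Let $\Omega$ be admissible and $d<s\le\infty$. In the category of vector
bundles and morphisms over $\bar\Omega$ which are of class $W^s$ and
holomorphic over $\Omega$, every short exact sequence splits, and every bundle
is generated by finitely many sections. Furthermore, some map in
$\cA^\infty(\Omega)^N$ has injective differential at all points of $\bar\Omega$.
\end{corollary}

\begin{proof}
Let $\sigma_j$ be local right inverses of a surjection $E'\to E''$ with kernel
$E$. Then $\sum_j\dibar\chi_j\,\sigma_j$ is a closed form of class $W^s$ with
values in $\operatorname{Hom}(E'',E)$. Subtracting a primitive from
$\sum_j\chi_j\sigma_j$ gives a splitting.

For the other assertions, Corollary \ref{smooth} lets us replace $s=\infty$ by
a finite $s>d+1$. Fix $p\in\bar\Omega$. Taylor's formula gives a holomorphic
quadratic polynomial $L$, in a chart, with $L(p)=\varphi(p)$ and
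$\re L\le\varphi-c|z-p|^2$ near $p$. Let $\sigma$ be a local holomorphic
section, $\chi$ a cutoff function equal to one near $p$, and
$u=\chi\sigma e^{L/\e}$. Then $N_\e(\dibar u)=O(e^{-c'/\e})$ for some $c'>0$,
and the same holds for $v=T_\e\dibar u$. The Sobolev embedding costs only a
power of $1/\e$. Hence the value at $p$ of the holomorphic section
$e^{-\varphi(p)/\e}(u-v)$ tends to $\sigma(p)$ as $\e\to0$. If $E$ is trivial,
$s>d+1$ and $\sigma=z_i-p_i$, then its differential at $p$ likewise tends to
$dz_i$. Compactness of $\bar\Omega$ completes the proof.
\end{proof}

\section{Lipschitz pseudoconvex subdomains}
Throughout \S\S3--5, $D\Subset S$ is a Lipschitz pseudoconvex domain and
$\varphi$ is a smooth strictly plurisubharmonic function on $S$. A level set
of a given function may be tangent to $bD$ in an uncontrolled way. The next
lemma removes this difficulty. The use of translated distance functions goes
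back to Kerzman and Rosay \cite{KR} and Demailly \cite{Dem}.

\begin{lemma}\label{subdomain}
Let $\rho$ be smooth and strictly plurisubharmonic near $\bar D$, and let
$a<b$. There is a Lipschitz pseudoconvex domain $\Omega$, possibly empty, with
$D\cap\{\rho<a\}\subset\Omega\subset D\cap\{\rho<b\}$.
\end{lemma}

\begin{proof}
A partition of unity gives a continuous inward vector field $\xi$ along $bD$.
Choose finitely many small charts, cutoff functions $\chi_j$ supported in them
with $\sum\chi_j^2>0$ on $bD$, vectors $e_j$ and a number $\gamma>0$ as
follows. In the $j$-th chart $|\xi-e_j|\le\gamma$, and all vectors within
$2\gamma$ of $e_j$ are uniformly inward. The Euclidean distance $\delta_j$ to
$bD$ in this chart then satisfies
\[
 \delta_j(z+tv)\ge\delta_j(z)+\gamma t
\]
for $z\in\bar D$ near $\supp\chi_j$, $|v-e_j|\le\gamma$ and small $t>0$. Also,
$-\log\delta_j$ is plurisubharmonic in $D$ near $\supp\chi_j$. Let $\ell_j$ be
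its mollification at scale $\e^2$, and put $u_j(z)=\e\exp\ell_j(z+\e e_j)$.
Near $\bar D\cap\supp\chi_j$ this function is smooth, and $\log u_j$ is
plurisubharmonic. With $C$ independent of $\e$ we have
\[
 u_j\le C\ \text{ on }\bar D\cap\supp\chi_j,\qquad
 du_j(\xi)\le-1/(C\e)\ \text{ on }bD\cap\supp\chi_j.
\]
Since $\cL_{u_j}\ge|\di u_j|^2/u_j$, the Cauchy--Schwarz inequality gives
$\cL_{\chi_j^2u_j}\ge-Cu_j\cL_\varphi$. Thus $u=\sum\chi_j^2u_j$ satisfies
$0\le u\le C$ and $\cL_u\ge-C\cL_\varphi$ on $\bar D$, and
$du(\xi)\le C-1/(C\e)$ on $bD$.

Fix $\eta>0$ so small that, for all small $\e$, the function $\psi=\rho+\eta u$
is strictly plurisubharmonic and $\psi\le\rho+(b-a)/2$ on $\bar D$. Then fix
$\e$ so small that $d\psi(\xi)<0$ on $bD$. Let $c\in((a+b)/2,b)$ be a regular
value of $\psi$, and put $\Omega=D\cap\{\psi<c\}$. This set is pseudoconvex.
It is Lipschitz because, at points of $bD\cap\{\psi=c\}$, the vector $\xi$ is
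inward for both $D$ and $\{\psi<c\}$.
\end{proof}

Each point of $\bar D$ is the center of a {\em special chart}. This is a
coordinate ball $B(5)=\{|z|<5\}$ with a vector $e$ such that $z+\e e\in D$ for
$z\in\bar D\cap\bar B(4)$ and all small $\e>0$. When a bundle is given, we
also require it to be trivial over $\bar D\cap B(5)$.

A compact set $K\subset\bar D$ is {\em $\cA(D)$-convex} if for each
$p\in\bar D\setminus K$ some $g\in\cA(D)$ satisfies $|g(p)|>\sup_K|g|$. The
empty set is allowed.

\begin{lemma}\label{convex}
If $K$ is $\cA(D)$-convex and $V$ is an open neighborhood of $K$ in $\bar D$,
then there is a smooth strictly plurisubharmonic function $\rho$ near $\bar D$
with $\rho<0$ on $K$ and $\rho>0$ on $\bar D\setminus V$.
\end{lemma}

\begin{proof}
Some finite sum $u=\sum|g_i|^{2k}$, with $g_i\in\cA(D)$, is less than $1$ on
$K$ and greater than $3$ outside $V$. We smooth it by Richberg's method. Take
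special charts whose balls $B_j(1)$ cover $\bar D$, and functions $\chi_j$ with
values in $[0,1]$ which equal $1$ on $B_j(1)$ and are supported in $B_j(2)$.
Given $\eta>0$, choose translates $u_j=u(\cdot+\e e_j)$ with $|u_j-u|<\eta/4$
on $\bar D\cap\bar B_j(4)$. For a constant $C$ independent of $\eta$, the
functions $u_j+\eta\chi_j+C\eta\varphi-2$ are smooth and strictly
plurisubharmonic near these sets. Outside $B_j(2)$ the $j$-th function is
smaller than the largest one by at least $\eta/2$. Their regularized maximum
is therefore well defined near $\bar D$. For small $\eta$ it has the required
signs.
\end{proof}

\section{Tubular neighborhoods of sections}
We shall use the standard facts that maps of class $\cW^s$ can be composed in
the fiber variables, that the fiberwise inverse function theorem holds for
them, and that these operations are continuous. For finite $s$ they reduce to
power series in a Banach algebra. Indeed, since $s>n$, dilating a small ball
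around $z_0$ to unit size makes the $W^s$ norm of $u-u(z_0)$ arbitrarily
small, uniformly for $u$ in a bounded set.

\begin{definition}
Let $f$ be a continuous section of $X$ over $\bar\Omega\subset\bar D$. A
{\em linearization of class $\cW^s$} around $f$ is a pair $(\tau,R)$ of maps
of class $\cW^s$. Here $\tau$ maps a neighborhood of $f(\bar\Omega)$ in
$X|_{\bar\Omega}$ to $\C^N$, $R$ is a fiber preserving map from a neighborhood
of the graph of $\tau\circ f$ in $\bar\Omega\times\C^N$ to $X$, and
$R(h(x),\tau(x))=x$ for all $x$ near $f(\bar\Omega)$.
\end{definition}

If $f$ is of class $\cW^s$, then $R(z,\tau(f(z))+t)$ is a dominating spray
with core $f$ in the sense of \cite{DF}. In this section $Y$ is an arbitrary
complex manifold, of dimension $l$.

\begin{proposition}\label{tube}
\begin{itemize}
\item[(a)] Let $X$ be of class $\cW^s$, $n<s<\infty$, and let $\Omega\subset D$
be Lipschitz pseudoconvex. Every section of class $\cW^s$ over $\bar\Omega$ has
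a linearization of class $\cW^s$.
\item[(b)] If $X$ is of class $\cA^\infty$, then every $f\in\Gamma^0_\cA(D,X)$
has a linearization of class $\cA^\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) We use Kuranishi's device from deformation theory. Cover $\bar\Omega$ by
finitely many open sets $U_i$ such that, over a neighborhood of
$\bar U_i\cap\bar\Omega$, there are fiber coordinates $y_i$ of class $\cW^s$ in
which the section $f$ is $y_i=0$. Write the transitions as
$y_i=g_{ij}(z,y_j)$. The matrices $g'_{ij}=\di_yg_{ij}(\cdot,0)$ define the
normal bundle $E$ of $f$. Put
\[
 C^0=\bigoplus_iW^s_\cO(U_i\cap\Omega)^l,\qquad
 C^1=\bigoplus_{i,j}W^s_\cO(U_i\cap U_j\cap\Omega)^l.
\]
The formula $\Psi(y)_{ij}=y_i-g_{ij}(\cdot,y_j)$ defines a holomorphic map from
a neighborhood of $0\in C^0$ to $C^1$. Its differential at $0$ is the
coboundary operator of $E$. The range of this operator is the closed subspace
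$Z\subset C^1$ of cocycles. Indeed, a cocycle $(c_{ij})$ is split by
$b_i=\sum_k\chi_kc_{ik}$, where $\chi_k$ is a partition of unity. The forms
$\dibar b_i$ define an element of $Z^s_1$, and we subtract the primitive given
by Proposition \ref{solution}.

Let $\Pi\colon C^1\to Z$ be the orthogonal projection. By the implicit
function theorem, $\{\Pi\Psi=0\}$ is a complex submanifold near $0$. Its
tangent space at $0$ is the space of holomorphic $W^s$ sections of $E$. Choose
generating sections $\sigma_1,\ldots,\sigma_N$ (Corollary \ref{AB}), and a
holomorphic map $t\mapsto y(t)$ from a ball in $\C^N$ to this submanifold with
$y(t)=\sum t_\nu\sigma_\nu+O(|t|^2)$. The identity
$g_{ik}=g_{ij}\circ g_{jk}$ gives, along $y(t)$,
\[
 \Psi_{ik}=\Psi_{ij}+g_{ij}(\cdot,y_j)-g_{ij}(\cdot,y_j-\Psi_{jk})
 =\Psi_{ij}+(g'_{ij}+O(|t|))\Psi_{jk}.
\]
If $\Psi(y(t))\not\equiv0$, its lowest nonzero homogeneous term therefore
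takes values in $Z$. This term is also annihilated by $\Pi$, a contradiction.
Hence the $y_i(t)$ patch to a map $R(z,t)$ of class $\cW^s$ with $R(z,0)=f(z)$.

By Corollary \ref{AB}, the surjection
$\di_tR(\cdot,0)\colon\bar\Omega\times\C^N\to E$ has a right inverse $\sigma$.
The map $R\circ\sigma$ is invertible near the zero section of $E$. We let
$\tau$ be the $\C^N$-component of $\sigma\circ(R\circ\sigma)^{-1}$.

(b) We construct an admissible tube around $f(\bar D)$; compare the Stein
neighborhoods of graphs in \cite{F07,Pol}. Choose small special charts, smooth
functions $\chi_i$ supported in the balls $B_i(4)$ with $\sum\chi_i^2=1$ on
$\bar D$, and fiber coordinates $y_i$ of class $\cA^\infty$ in which $f$ is
given by $y_i=f_i(z)$. On a fixed compact neighborhood of $f(\bar D)$ put
$d^2=\sum\chi_i^2|y_i-f_i|^2$. Then $|y_i-f_i|\approx d$ over $\supp\chi_i$.
For small $\eta>0$ choose translates $f_i'$ of $f_i$, holomorphic near
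$\bar D\cap\supp\chi_i$, with $|f_i'-f_i|\le\eta^2$ there. Put
\[
 u_i=y_i-f'_i,\qquad q=\sum_i\chi_i^2|u_i|^2.
\]
The function $q$ is smooth, and $|\sqrt q-d|\le\eta^2$. Consider the form
$A=\sum_i|\chi_i\di u_i+2u_i\di\chi_i|^2$. Differentiation gives
\[
 |\di q|^2\le qA,\qquad
 \cL_q=A+\sum_i|u_i|^2\big(\cL_{\chi_i^2}-4|\di\chi_i|^2\big).
\]
On $\{d>2\eta^2\}$ we have $|u_i|^2\le Cq$ over $\supp\chi_i$, with $C$
independent of $\eta$. Hence $\log q+M\varphi\circ h$ is plurisubharmonic
there, for a constant $M$ independent of $\eta$. Let
\[
 \Omega=h^{-1}(D)\cap\{qe^{M\varphi\circ h}<\eta^2\}.
\]
For small $\eta$, $\bar\Omega$ is a compact neighborhood of $f(\bar D)$ in $X$.
On its lateral boundary $\{qe^{M\varphi\circ h}=\eta^2\}$ we have
$d\approx\eta$, so $\Omega$ is locally pseudoconvex. At a point of the lateral
boundary, the vertical vector $V=(y_j-f_j)\cdot\di/\di y_j$ satisfies
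$Vu_i=u_i+O(\eta^2)$. Hence $Vq=q+O(\eta^3)\ne0$. It follows that $\Omega$ is
Lipschitz: at a corner, lift an inward vector of $D$ and add a large vertical
vector along which $q$ decreases. Finally, $\cL_q$ is positive on vertical
vectors, so $q+M'\varphi\circ h$ is strictly plurisubharmonic on $\bar\Omega$
for large $M'$. Thus $\Omega$ is admissible.

Corollary \ref{AB} gives $\tau\in\cA^\infty(\Omega)^N$ with injective
differential. It also gives a subbundle $F\subset\bar\Omega\times\C^N$ of class
$\cA^\infty$ complementary to the image under $d\tau$ of the vertical tangent
bundle. The map $F\ni(x,v)\mapsto(h(x),\tau(x)+v)$ is injective on the compact
set $f(\bar D)\times\{0\}$ and is locally invertible at each point of this set.
It is therefore invertible near this set. We let $R$ be the $x$-component of
the inverse.
\end{proof}

\begin{lemma}\label{family}
Let $Q\subset P$ be compact metric spaces and let $p\mapsto f_p$ be a
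continuous map $P\to\Gamma(\bar D,X)$. Suppose that each $f_p$ has a
linearization of class $\cW^s$ over $\bar\Omega$, and over $\bar D$ if $p\in Q$.
Then these linearizations $(\tau_p,R_p)$ can be chosen to depend continuously
on $p$ in the $\cW^s$ topology, with domains of uniform size, and to be defined
over $\bar D$ for all $p$ in a neighborhood of $Q$.
\end{lemma}

\begin{proof}
A linearization around $f_p$ is also one around all uniformly close sections.
Cover $P$ by open sets $P_1,\ldots,P_M$ such that a single pair $(\tau_i,R_i)$
serves for all $p\in\bar P_i$, and is defined over $\bar D$ if $\bar P_i$ meets
$Q$. Choose continuous $\lambda_i,\mu_i\colon P\to[0,1]$, supported in $P_i$,
such that $\mu_i=1$ on $\supp\lambda_i$ and the interiors of the sets
$\{\lambda_i=1\}$ cover $P$. Put $\tau_p=(\mu_i(p)\tau_i)_{i=1}^M$. For
$t=(t_1,\ldots,t_M)$ near $\tau_p(f_p(z))$ define $x_0=f_p(z)$ and
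\[
 x_i=R_i\big(z,(1-\lambda_i(p))\tau_i(x_{i-1})+\lambda_i(p)t_i\big),
\]
where this means $x_i=x_{i-1}$ if $\lambda_i(p)=0$. Set $R_p(z,t)=x_M$.
Locally in $p$ some $\lambda_i$ equals $1$, and then $x_i,\ldots,x_M$ do not
depend on $x_0,\ldots,x_{i-1}$. Thus $R_p$ is of class $\cW^s$ and is
continuous in $p$. If $t=\tau_p(x)$, then $x_i=\cdots=x_M=x$ for this index $i$.
\end{proof}

\section{The Oka principle up to the boundary}
Let $X\to\bar D$ be a bundle of class $\cW^s$, $n<s\le\infty$, with Oka fiber
$Y$. Let $P$ be a compact polyhedron and $Q$ a subpolyhedron, possibly empty.
A {\em family} is a continuous map $P\ni p\mapsto f_p\in\Gamma(\bar D,X)$ which
restricts to a continuous map $Q\to\Gamma^s_\cW(D,X)$. It is {\em holomorphic
over} a relatively open set $V\subset\bar D$ if $f_p|_V$ is of class $\cW^s$
and depends continuously on $p\in P$ in that topology. Homotopies of families
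consist of continuous sections and are fixed for $p\in Q$.

\begin{theorem}\label{main-bis}
Let $K\subset\bar D$ be $\cA(D)$-convex, and let $f$ be a family which is
holomorphic over a neighborhood of $K$. Then $f$ is homotopic to a family $f'$
which is holomorphic over $\bar D$. Over a fixed neighborhood of $K$, the
homotopy can be chosen arbitrarily close to $f$ uniformly, and $f'$
arbitrarily close to $f$ in the $\cW^s$ topology.
\end{theorem}

We shall use the parametric Oka principle without boundary, due to
Forstneri\v c \cite{F09}, \cite[Theorem 5.4.4]{Fbook}:

\begin{itemize}
\item[(OP)] Let $L$ be a compact $\cO(M)$-convex set in a Stein manifold $M$,
and let $Q_1\subset P$ be compact sets in a Euclidean space. Let
$F\colon P\times M\to Y$ be continuous, with $F_p$ holomorphic on $M$ for
$p\in Q_1$ and on a fixed neighborhood of $L$ for all $p$. Then there is a
homotopy $F^u$ $(0\le u\le1,\ F^0=F)$, fixed on $Q_1\times M$ and arbitrarily
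close to $F$ on $P\times L$, such that every $F^1_p$ is holomorphic on $M$.
\end{itemize}

In the following inductive step, sublevel sets are taken in $\bar D$. No
assumption is made on their topology or on the critical points of the functions.

\begin{lemma}\label{step}
Let $s<\infty$. Let $\rho'\le\rho$ be smooth strictly plurisubharmonic
functions near $\bar D$ which agree outside the ball $B(1)$ of a special chart.
Every family $f$ which is holomorphic near $\{\rho\le0\}$ is homotopic to a
family which is holomorphic near $\{\rho'\le0\}$. The approximation statements
of Theorem \ref{main-bis} hold over a fixed neighborhood of $\{\rho\le0\}$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ such that $f$ is holomorphic near $\{\rho\le4\delta\}$. The
identity of $P$ can be deformed, by an arbitrarily small homotopy fixed on $Q$,
to a map sending a closed neighborhood $Q_1$ of $Q$ into $Q$. After composing
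with this map we may assume that $p\mapsto f_p$ is continuous from $Q_1$ to
$\Gamma^s_\cW(D,X)$. Lemma \ref{subdomain} gives Lipschitz pseudoconvex domains
with
\begin{gather*}
 D\cap\{\rho<3\delta\}\subset\Omega\subset\{\rho<4\delta\},\\
 D\cap\{\rho'<\delta/3\}\subset\Omega'\subset\{\rho'<\delta/2\}.
\end{gather*}

{\em Step 1: A spray.}
By Proposition \ref{tube}(a) and Lemma \ref{family} there are linearizations
$(\tau_p,R_p)$ over $\bar\Omega$, and over $\bar D$ for $p$ in an open set
$Q'\supset Q_1$. Put $g_p=\tau_p\circ f_p$. Choose a continuous function
$\lambda\colon P\times\bar D\to[0,1]$ which equals $1$ on
$(P\times\{\rho\le2\delta\})\cup(Q_1\times\bar D)$ and is supported in
$(P\times\{\rho<3\delta\})\cup(Q'\times\bar D)$. For a small $c>0$ set
\[
 F_p(z,t)=R_p(z,g_p(z)+\lambda(p,z)t),\qquad t\in\C^N,\ |t|<4c,
\]
with $F_p(z,t)=f_p(z)$ outside the support of $\lambda$. This map is of class
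$\cW^s$ over $\{\rho<2\delta\}$, and over $\bar D$ if $p\in Q_1$.

We take $c$ so small that, for $z\in\{\rho\le2\delta\}$ and $|t|\le2c$, the map
$x\mapsto R_p(z,\tau_p(x)+t)$ is invertible on a neighborhood of $f_p(z)$ in
the fiber. This is possible because it is the identity for $t=0$. Its inverse
$\Theta_p(\cdot,t)$ is defined on a neighborhood of uniform size of
$F_p(z,t)$, and it maps this point to $f_p(z)$.

{\em Step 2: Local approximation.}
Identify sections over $\bar D\cap B(5)$ with maps to $Y$. For small $\e>0$,
the translate by $\e e$ of $\bar B(4)\cap\{\rho\le\delta\}$ has a compact
neighborhood in $D\cap B(5)\cap\{\rho<2\delta\}$. The hull $L_0$ of this
neighborhood in the Stein manifold $D\cap B(5)$ still lies in
$\{\rho<2\delta\}$, because holomorphic and plurisubharmonic hulls coincide.
Apply (OP) to $F$ with
\[
 M=(D\cap B(5))\times\{|t|<4c\},\qquad L=L_0\times\{|t|\le3c\}.
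\]
Choose a continuous $\kappa\colon P\to[0,1]$ which vanishes on $Q$ and equals
$1$ outside $Q_1$. Put
\[
 G_p(z,t)=F_p^1(z+\e\kappa(p)e,t),\qquad z\in\bar D\cap B(4).
\]
For $p\in Q_1$ this is a translate of $F_p$, which is defined up to $bD$. For
$\kappa(p)=1$ it is holomorphic across $bD$. Hence $G_p$ is of class $\cW^s$
and is continuous in $p$, and $G_p=F_p$ for $p\in Q$. Translation is continuous
on $W^s$. So, choosing first $\e$ small and then the approximation in (OP)
close, we make $G_p$ as close as we wish to $F_p$ in the $\cW^s$ topology on
$(B(4)\cap\{\rho<\delta\})\times\{|t|<2c\}$, uniformly in $p$.

{\em Step 3: Gluing.}
Put $A_0=\Omega'\setminus\bar B(2)$, $A_1=\Omega'\cap B(3)$ and
$A_{01}=A_0\cap A_1$. Note that $\bar A_0\subset\{\rho\le\delta/2\}$. Let
$\chi$ be a smooth function which equals $1$ near $\bar B(2)$ and is supported
in $B(3)$. Let $T$ be a solution operator on $\Omega'$ from Proposition
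\ref{solution}. The formulas
\[
 \mathsf A\xi=\chi\xi-T(\xi\,\dibar\chi),\qquad
 \mathsf B\xi=(\chi-1)\xi-T(\xi\,\dibar\chi)
\]
define bounded operators from $W^s_\cO(A_{01})$ to $W^s_\cO(A_0)$ and
$W^s_\cO(A_1)$, respectively. They satisfy $\mathsf A\xi-\mathsf B\xi=\xi$ on
$A_{01}$ and do not depend on $G$. Over $\bar A_{01}$ define
\[
 \gamma_p(z,t)=\tau_p\big(\Theta_p(G_p(z,t),t)\big)-g_p(z).
\]
By the definition of $\Theta_p$,
\begin{equation}\label{transition}
 R_p\big(z,g_p(z)+t+\gamma_p(z,t)\big)=G_p(z,t).
\end{equation}
The holomorphic map $t\mapsto\gamma_p(\cdot,t)\in W^s_\cO(A_{01})^N$ is
arbitrarily small on $\{|t|<c\}$, and it vanishes for $p\in Q$. Expanding it in
a power series in $t$, we see that $\xi\mapsto\gamma_p(\cdot,\mathsf B\xi)$ is
a contraction of a fixed small ball in $W^s_\cO(A_{01})^N$. Its fixed point
$\xi_p$ is continuous in $p$, arbitrarily small, and zero for $p\in Q$. Put
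$a_p=\mathsf A\xi_p$ and $b_p=\mathsf B\xi_p$. Then
$a_p=b_p+\gamma_p(\cdot,b_p)$ on $A_{01}$. By \eqref{transition}, the formulas
\[
 f'_p(z)=R_p(z,g_p(z)+a_p(z))\ \text{ on }\bar A_0,\qquad
 f'_p(z)=G_p(z,b_p(z))\ \text{ on }\bar A_1
\]
define a section of class $\cW^s$ over $\bar\Omega'$. It is continuous in $p$
and equals $f_p$ for $p\in Q$. It is $\cW^s$-close to $f_p$ over
$\{\rho<\delta/3\}$, and uniformly close to $f_p$ over $\bar A_0$.

{\em Step 4: The homotopy.}
Extend $b$ continuously from $P\times\bar A_1$ to $P\times\bar D$, keeping it
small and equal to zero for $p\in Q$. Over $\bar D\cap B(4)$ follow, one after
another, the homotopies
\[
 f_p(z+u\e\kappa(p)e),\qquad F_p^u(z+\e\kappa(p)e,0),\qquad G_p(z,ub_p(z))
 \qquad(0\le u\le1).
\]
They are fixed for $p\in Q$ and stay close to $f_p$ over $\{\rho\le\delta\}$.
Multiply the time parameter of the combined homotopy by a cutoff function of
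$z$ which equals $1$ on $\bar B(3)$ and is supported in $B(4)$. We obtain a
homotopy over $\bar D$ from $f$ to a family $f''$. This family equals $f'$ over
$\bar A_1$ and is close to $f$ over $\bar A_0$.

Finally, let $\mu\colon\bar D\to[0,1]$ be continuous, equal to $1$ on
$\{\rho'\le\delta/4\}$ and supported in $\{\rho'<\delta/3\}$. Over $\bar A_0$
follow the homotopy
\[
 R_p\big(z,(1-u\mu(z))\,\tau_p(f''_p(z))+u\mu(z)\,\tau_p(f'_p(z))\big).
\]
It is stationary in $B(3)$ and outside $\supp\mu$, so it extends as a
stationary homotopy to the rest of $\bar D$. The final family equals $f'$ over
$\{\rho'<\delta/4\}$. The approximation statements hold over
$\{\rho<\delta/4\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-bis}]
Suppose first that $s<\infty$. By Lemma \ref{convex} there is $\rho_0$ such
that $K\subset\{\rho_0<0\}$ and $f$ is holomorphic near $\{\rho_0\le0\}$.
Choose smooth functions $\chi_1,\ldots,\chi_k\ge0$, supported in the unit balls
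of special charts, with $\sum\chi_i=1$ near $\bar D$. Starting from $\rho_0$,
subtract $\eta\chi_1,\ldots,\eta\chi_k,\eta\chi_1,\ldots$ in cyclic order. Near
$\bar D$ each full cycle subtracts the constant $\eta$. Hence for small
$\eta>0$ all the resulting functions are strictly plurisubharmonic, and after
finitely many steps we reach one which is negative on $\bar D$. Applying Lemma
\ref{step} at each step proves the theorem, with approximation over
$\{\rho_0<0\}$.

If $s=\infty$, apply this with an arbitrarily large finite exponent $s_0$ to
obtain $f'$. Proposition \ref{tube}(b) and Lemma \ref{family} give
linearizations $(\tau_p,R_p)$ of class $\cA^\infty$ around $f'_p$ over
$\bar D$. The map $p\mapsto g_p=\tau_p\circ f'_p$ is continuous from $P$ to
$W^{s_0}_\cO(D)^N$, and from $Q$ to $\cA^\infty(D)^N$. By Corollary
\ref{smooth} it can be approximated by a continuous map
$g'\colon P\to\cA^\infty(D)^N$ which agrees with $g$ on $Q$. To see this, use a
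partition of unity on $P$ to patch locally constant approximants with the
composition of $g|_Q$ and a neighborhood retraction onto $Q$. The homotopy
$R_p(z,(1-u)g_p(z)+ug'_p(z))$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sobolev}]
Part (i) follows from Theorem \ref{main-bis} with $K=\emptyset$, $P$ a ball of
any dimension and $Q$ its boundary.

For (ii) we use the following fact \cite[Theorems 4.1 and 4.2]{JK}. On a
bounded Lipschitz domain with boundary distance $\delta$, and for
$0<\theta<1$, the $W^\theta$ norm of a harmonic function $u$ is controlled by
the $L^2$ norms of $u$ and $\delta^{1-\theta}\nabla u$. If $u$ is bounded, then
$|\nabla u|\le C/\delta$, and $\delta^{-\theta}\in L^2$ for $\theta<\frac12$.
Apply this locally to the derivatives of order $r$ of the transition maps. It
follows that $X$ is of class $\cW^s$ for $n<s<r+\frac12$. Now use (i) and the
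embedding $W^s\subset\cC^\sigma$ for $\sigma<s-n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $r=\infty$ is Theorem \ref{Sobolev}(i) with $s=\infty$. Let
$r<\infty$. We claim that every continuous map $f$ from a point or a sphere $P$
to $\Gamma^r_\cA(D,X)$ is homotopic, in that space, to a continuous map into
$\Gamma^\infty_\cA(D,X)$.

The claim implies the theorem. Indeed, it shows that the inclusion is
bijective on path components. It is surjective on homotopy groups by the case
$r=\infty$. If a sphere in $\Gamma^r_\cA$ is null-homotopic in $\Gamma$, we move
it into $\Gamma^\infty_\cA$, where it is null-homotopic by the case $r=\infty$.

To prove the claim, take linearizations $(\tau_p,R_p)$ of class $\cA^\infty$
around $f_p$, and put $g_p=\tau_p\circ f_p\in\cA^r(D)^N$. Choose $c>0$ such
that $R_p(z,t)$ is defined for $|t-g_p(z)|<4c$. Choose points
$p_1,\ldots,p_M$ and a partition of unity $\lambda_i$ on $P$ such that
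$\hat g_p=\sum_i\lambda_i(p)g_{p_i}$ satisfies $|\hat g_p-g_p|<c/2$. For
$t=(t_0,\ldots,t_M)\in(\C^N)^{M+1}$ put
\begin{gather*}
 K=\{(z,t)\colon z\in\bar D,\ |t_0|\le c,\ |t_i-g_{p_i}(z)|\le c\
 (1\le i\le M)\},\\
 \Phi_p(z,t)=R_p\Big(z,t_0+\sum_i\lambda_i(p)t_i\Big).
\end{gather*}
Let $\mathbb B$ be a ball centered at $0$ with $K\subset\bar D\times\mathbb B$.
Then $\wt D=D\times\mathbb B$ is Lipschitz pseudoconvex and $K$ is
$\cA(\wt D)$-convex. The maps $\Phi_p$ are sections of class $\cA^\infty$ of
the pullback of $X$ near $K$. They extend to continuous sections over the
closure of $\wt D$, by retracting each $t_i$ radially onto a ball slightly
larger than the one defining $K$. Theorem \ref{main-bis} gives sections
$\Phi'_p$ of class $\cA^\infty(\wt D)$, continuous in $p$, which approximate
$\Phi_p$ uniformly on $K$.

For $x$ near $f_p(z)$ in the fiber over $z$, put
\[
 t_p(x)=(\tau_p(x)-\hat g_p(z),g_{p_1}(z),\ldots,g_{p_M}(z)).
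\]
On a neighborhood of $f_p(z)$ of uniform size we have $(z,t_p(x))\in K$ and
$\Phi_p(z,t_p(x))=x$. The holomorphic map $x\mapsto\Phi'_p(z,t_p(x))$ is thus
close to the identity there. It takes the value $f_p(z)$ at a unique nearby
point $x_p(z)$, at which its differential is invertible. By the implicit
function theorem, $x_p\in\Gamma^r_\cA(D,X)$ and $x_p$ depends continuously on
$p$. Hence $\Phi'_p(z,u\,t_p(x_p(z)))$, $0\le u\le1$, is a homotopy in
$\Gamma^r_\cA(D,X)$ from the smooth sections $\Phi'_p(\cdot,0)$ to $f_p$.
\end{proof}

\section{Bundles without regular holomorphic sections}
In this section we prove Theorem \ref{examples}. Put $m=n-1$ and use
coordinates $(z,w)\in\C^m\times\C$. Given $D\Subset\C^n$, let $\cE^r$ be the
space of functions on $\bar D\cap\{|z_1|\le\frac12\}$ which are holomorphic in
$D\cap\{|z_1|<\frac12\}$ and extend to $\C^n$ with bounded continuous
derivatives up to order $r$. With the quotient topology it is a Banach space,
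or a Fr\'echet space if $r=\infty$.

For $g\in\cE^r$, glue the trivial bundles with fiber $\C$ over
$\{|z_1|<\frac12\}$ and $\{|z_1|>\frac14\}$ by $y_2=y_1+g/z_1$. This gives an
$\cA^r_\C(D)$-bundle $X_g$. A holomorphic section of $X_g$ of class
$\cC^\sigma$, $\sigma\le r$, gives the holomorphic function
$H=z_1y_2=z_1y_1+g\in\cC^\sigma(\bar D)$, which equals $g$ on $\{z_1=0\}$. By
the open mapping theorem, either the set of $g$ admitting such an extension
$H$ is meager in $\cE^r$, or every $g$ has an extension with
\begin{equation}\label{extension}
 \|H\|_{\cC^\sigma}\le C\|g\|_{\cE^r}.
\end{equation}
(If $r=\infty$, the right side is a seminorm of some finite order.) So it
suffices to disprove \eqref{extension}. In (b) we do so for countably many
$\sigma$ and apply Baire's theorem.

Given $c\in[m-\frac12,m)$ and a large integer $N$, define $\eta$ by
$\eta^c=2^{-(m-c)N}$, and put
\[
 \psi(z)=\frac c2\log\Big(\eta^2+\sum_{i=1}^m|z_i^N-1|^2\Big),\qquad p=N^2.
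\]
This function is smooth and plurisubharmonic. On bounded sets $|\psi|\le CN$
and $|\nabla\psi|\le CN/\eta$. Here and below, $C$ does not depend on $c$, $N$
or the number $k$ in the next lemma.

\begin{lemma}\label{obstruction}
Let $k\ge N^3$, and let $\zeta$ be an affine function of $w$ with
$1\le|\zeta'|\le2$. Assume that
\begin{itemize}
\item[(i)] $k\re\zeta+\psi(z)<0$ on $D$, and
\item[(ii)] $D$ contains the disc $\{z\}\times\{|k\zeta+p|<p-\psi(z)\}$ whenever
$\max_i|z_i|\le2$.
\end{itemize}
If \eqref{extension} holds with $r<\infty$ and $N$ is large, then
\begin{equation}\label{necessary}
 1\le CN^{1+2\sigma}k^{r-\sigma}2^{-(m-c)N}.
\end{equation}
\end{lemma}

\begin{proof}
Let $g=(z_2\cdots z_m)^{N-1}e^{k\zeta}$, an empty product being $1$. On
$\{|z_1|\le\frac23\}$ we have $|z_1^N-1|\ge\frac13$. Hence the derivatives of
$\psi$ of order $j\ge1$ are $O(N^j)$ there. Since $c\ge m-1$, we also have
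$\prod_{i\ge2}\max\{1,|z_i|\}^N\le Ce^\psi$ there. Multiply $g$ by
$\chi(k\re\zeta+\psi)$, where $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on
$[1,\infty)$, and by a fixed cutoff function supported in $\{|z_1|<\frac23\}$.
In view of (i), this shows that $\|g\|_{\cE^r}\le Ck^r$.

Let $H$ be as in \eqref{extension}, and put
$v(z)=k^{-p}e^p\,\di_\zeta^pH|_{\zeta=-p/k}$. This function is holomorphic near
the closed polydisc of radius $2$, and
$v(0,z_2,\ldots,z_m)=(z_2\cdots z_m)^{N-1}$. Subtract from $H(z,\cdot)$ its
Taylor polynomial of degree $<\sigma$, and apply Cauchy's estimate on the disc
in (ii). As $\psi^2\le Cp$, we have $(1-\psi/p)^{-p}\le Ce^\psi$. Together with
Stirling's formula this gives
\[
 |v|\le Ck^r\,\frac{p!\,e^p}{k^p}\Big(\frac{p-\psi}{k}\Big)^{\sigma-p}
 \le Me^\psi,\qquad M=CN^{1+2\sigma}k^{r-\sigma}.
\]
Average $(z_2\cdots z_m)^{1-N}v$ over rotations of the variables by $N$-th
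roots of unity. The result is $V(z_1^N,\ldots,z_m^N)$, where $V$ is holomorphic
on the polydisc of radius $2^N$ and $V(0)=1$. At the roots of unity
$e^\psi=\eta^c$, so $|V(1,\ldots,1)|\le M2^{-(m-c)N}$. The estimate on the
torus $|z_i|=2$ gives $|V|\le CM2^{cN-(m-1)N}$. By the Schwarz lemma,
$|V(1,\ldots,1)-V(0)|\le CM2^{-(m-c)N}$. Adding the two bounds proves
\eqref{necessary}.
\end{proof}

It remains to find domains satisfying (i) and (ii) for a sequence of data
$c_j,N_j,k_j,\zeta_j$ which violates \eqref{necessary}. We write $\eta_j$ and
$\psi_j$ for the corresponding numbers and functions.

\begin{proof}[Proof of Theorem \ref{examples} (b) and (c)]
Choose pairwise disjoint caps
$\{|w|\le1,\ \re(e^{-i\theta_j}w)\ge1-2d_j\}$, with $0<d_j\le\frac14$ and
$d_j\to0$. Put $\zeta_j=e^{-i\theta_j}w-1+d_j$ and
\begin{gather*}
 \rho=\max\Big\{|w|-1,\ \sup_j\big(\re\zeta_j+\psi_j(z)/k_j\big)\Big\},\\
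 D=\{(z,w)\colon\max_i|z_i|<3,\ \rho(z,w)<0\}.
\end{gather*}
We take $N_j$ so large that $N_j^2/k_j\le1/N_j$ is much smaller than $d_j$.
Then the $j$-th condition removes only points of the $j$-th cap, and (i) and
(ii) hold for each $j$. Since $\psi_j/k_j\to0$ uniformly on bounded sets,
$\rho$ is continuous and plurisubharmonic. Hence $D$ is pseudoconvex. Also,
$\rho$ is convex and $1$-Lipschitz in $w$, and $\rho(z,0)\le-\frac12$. Near a
zero $(z_0,w_0)$ of $\rho$, it therefore decreases at a definite rate in the
direction $(0,-w_0)$. So $\{\rho=0\}$ is locally a continuous graph. Wherever
$\rho$ is Lipschitz, the vector $(-\e z,-w)$ with small $\e>0$ is inward for $D$.

For (b), let $c_j\to m$, take $N_j$ so large that $(m-c_j)N_j\ge\sqrt{N_j}$,
and put $k_j=N_j^3/\eta_j$. Then $\rho$ is Lipschitz, and so is $D$. If
$0\le\sigma\le r$ and $r-\sigma<m$, the right side of \eqref{necessary} is a
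fixed power of $N_j$ times $C\eta_j^{c_j-(r-\sigma)}$. It tends to zero.

For (c), let $m=1$, $c_j=\frac12$ and $k_j=N_j^3$. Near $|z|=3$ we have
$|\nabla\psi_j|\le CN_j$, so $D$ is Lipschitz there. Thus $bD$ is everywhere
locally a continuous graph. For $\sigma=0$ and any finite $r$, the right side
of \eqref{necessary} is $CN_j^{1+3r}2^{-N_j/2}$. It tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples} (a)]
Let $m=1$, $c_j=\frac12$ and $N_j\to\infty$. For $\sigma=r$, inequality
\eqref{necessary} fails for large $j$, however large the $k_j$ are chosen.

Take disjoint closed intervals $I_j\subset(0,\frac12)$ converging to $0$. Let
$q$ be a smooth function on $\R$ with $q(0)=q'(0)=0$ and $0\le q''\le1$, such
that $q''$ vanishes exactly on $\{0\}\cup\bigcup_jI_j$. Let $\ell_j$ be the
affine function which equals $q$ on $I_j$. Choose smooth functions $\beta_j$
with values in $[0,1]$, equal to $1$ near $I_j$, whose supports are disjoint
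compact intervals in $(0,1)$. Let $\lambda\ge0$ be a smooth convex function on
$[0,\infty)$ which vanishes on $[0,10]$ and tends to infinity. With $w=x+iy$,
put
\[
 \rho_0=x+q(y)+\lambda(|z|^2+|w|^2),\qquad
 \rho=\rho_0+\sum_j\beta_j(y)^2\psi_j(z)/k_j.
\]
The function $\rho_0$ is a convex exhaustion with negative minimum. Work on a
closed ball containing $\{\rho_0\le1\}$, and let $D=\{\rho<0\}$ in this ball.
If the $k_j$ grow fast enough, the series converges in $\cC^\infty$ and is
$\cC^1$-small. Then $D$ is smoothly bounded.

A direct computation gives $|\di_z\psi_j|^2\le C_j\,\di_z\di_{\bar z}\psi_j$ on
the ball. So the Levi form of $\beta_j^2\psi_j$ is at least $-C'_j|dw|^2$ where
$y\in\supp\beta_j'$, and is nonnegative elsewhere. Since $q''>0$ on the compact
set $\supp\beta'_j$, the function $\rho$ is plurisubharmonic if the $k_j$ are
large. Hence $D$ is pseudoconvex.

Let $\zeta_j$ be the affine function with $\re\zeta_j=x+\ell_j(y)$ which
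vanishes at $w_j=-q(y_j)+iy_j$, where $y_j$ is the midpoint of $I_j$. For
$|z|\le2$ and $w$ near $w_j$ we have $\rho=\re\zeta_j+\psi_j/k_j$. So (ii) holds
for large $k_j$.

As $q$ is strictly convex between the intervals, there are $d_i>0$ such that
$q-\ell_i\ge2d_i$ where $\beta_i\ne1$, and $q-\ell_j\ge2d_i$ on $\supp\beta_i$
for all $j\ne i$. Require that $|\psi_i|/k_i\le d_i$ on the ball. Then for each $j$
\[
 q-\ell_j+\sum_i\beta_i^2\psi_i/k_i\ge\psi_j/k_j.
\]
This is clear where $\beta_j=1$. Elsewhere the left side is at least
$(q-\ell_j)/2\ge d_j$. Hence $\rho\ge\re\zeta_j+\psi_j/k_j$, which gives (i).
\end{proof}

Our results leave two questions open.

\begin{problem}\label{open}
Can the bound $\sigma<r-n+\frac12$ in Theorem \ref{Sobolev}(ii) be replaced by
$\sigma<r-n+1$? Does Theorem \ref{main} hold for pseudoconvex domains with
H\"older continuous boundary?
\end{problem}

\end{document}
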